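\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}

\begin{document}

\title{Terminal and $F$-rational singularities under general hyperplane sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an algebraically closed field of any characteristic $p>0$. We construct a terminal affine hypersurface over $k$ whose general hyperplane section is not log canonical, and an $F$-rational affine threefold whose general hyperplane section does not have rational singularities. Both conclusions hold for every embedding in projective space. We also show that Bertini's theorem fails for klt and for canonical singularities in dimension at most $\log_2\log_2p+O(1)$, and for klt threefolds in characteristics $2$ and $3$.
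\end{abstract}

\maketitle

\section{Introduction}

Let $X\subseteq\bP^N$ be a normal quasi-projective variety over an algebraically closed field $k$, and let $H$ be a general hyperplane section of $X$. In characteristic zero, if $X$ is terminal, canonical, klt or log canonical, then so is $H$ \cite[Lemma 5.17]{KM}, and the same is true of rational singularities. One pulls the hyperplanes back to a resolution and applies Bertini's theorem for base point free linear systems. These statements underlie many inductive arguments in birational geometry.

In characteristic $p>0$ Bertini's theorem for base point free systems is false, and it is a basic question whether the conclusions about $H$ nevertheless survive. The answer is yes for $F$-pure and strongly $F$-regular singularities, by Schwede and Zhang \cite{SZ}, and for singularities that are both $F$-rational and $F$-pure, by De Stefani, Polstra and Simpson \cite{DPS}. For the singularities of the minimal model program, the question was taken up by Sato and Takagi, and the known results are in dimension three.

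\begin{theorem}[Sato--Takagi \cite{ST}, Sato \cite{Sat}]\label{thm:known}
Let $X\subseteq \bP^N$ be a normal quasi-projective threefold over an algebraically closed field of characteristic $p>0$, and let $H$ be a general hyperplane section.
\begin{enumerate}
\item If $X$ is canonical, then $H$ is canonical.
\item If $p>3$ and $X$ is klt (resp.\ log canonical), then $H$ is klt (resp.\ log canonical).
\end{enumerate}
\end{theorem}

We show that in higher dimension the answer is negative for all four classes, in every characteristic. Re-embedding $X$ does not help, and neither does any lower bound on the discrepancies over the singular locus. Throughout, an \emph{embedding} is a locally closed embedding in a projective space. Define $\sigma_0=1$ and $\sigma_{j+1}=\sigma_j(\sigma_j+1)$, so that the sequence begins $1,2,6,42,1806$.

\begin{theorem}[Corollaries \ref{cor:terminal}, \ref{cor:canonical} and \ref{cor:klt}]\label{thm:mainMMP}
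Let $k$ be an algebraically closed field of characteristic $p>0$. There are affine varieties over $k$ of each of the following kinds whose general hyperplane section, in every embedding, is not log canonical.
\begin{enumerate}
\item A terminal hypersurface. Given $\mu\geq2$, it can be chosen so that all divisors centered in its singular locus have log discrepancy at least $\mu$.
\item A canonical hypersurface, of dimension four if $p\leq5$, and of dimension at most $n$ if $2p\leq\sigma_{n-3}$.
\item A klt variety of dimension $n$, if $n\geq3$ and $p<2\sigma_{n-2}$.
\end{enumerate}
\end{theorem}

For $n=3$ the condition in (3) reads $p\leq3$, so the restriction on $p$ in Theorem \ref{thm:known}(2) is sharp. For $n=4$ and $n=5$ it reads $p\leq11$ and $p\leq83$. For rational singularities, dimension three suffices in all characteristics.

\begin{theorem}[Theorem \ref{thm:Frational}]\label{thm:mainF}
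Over every algebraically closed field of positive characteristic there is an $F$-rational affine threefold whose general hyperplane section, in every embedding, has a singular point that is neither rational nor $F$-injective.
\end{theorem}

Our starting point is the method of Ma, Page, R.G., Taylor and Zhang \cite{MPRTZ}. They compute the parameter test submodule of a generic link by expanding the $(p^e-1)$-st powers of generic combinations $\sum_j u_{ij}f_j$. The trace map separates the terms of the expansion according to their monomials in the $u_{ij}$, and the terms involving only two of the $f_j$ survive because $\binom{p^e-1}{\beta}\neq0$. The characteristic zero model for this is Niu's comparison of generic links with pairs \cite{Niu}. We apply the method to generic combinations of \emph{$p$-th powers}, such as $y^p+tz^p$. While $t$ is an independent variable, the two terms can be separated, and the singularities are mild. A hyperplane transverse to the $t$-axis replaces $t$ by $c+\psi$, where $c\in k$ and $\psi$ vanishes along the axis. The combination becomes $(y+c^{1/p}z)^p+\psi z^p$, whose second term has moved to higher order. We choose the remaining terms so that this loss is decisive.

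Inseparability of this kind is behind the failure of Bertini's theorem for weak normality \cite{CGM}, $F$-injectivity \cite{SZ} and test ideals \cite{Byd}. The closest construction to Theorem \ref{thm:mainF} that we know is that of Quinlan-Gallego, Simpson and Singh \cite{QSS}, who showed with graded rings that $F$-rationality can be lost under an inseparable extension of the ground field. We also recall, but have not been able to verify, an announcement by Polstra and Simpson of a higher-dimensional counterexample to Bertini's theorem for $F$-rationality in characteristic two, so we claim no priority for the bare failure of that statement. We know of no earlier counterexample for terminal, canonical, klt or rational singularities.

Section 2 collects the facts we need and proves a criterion for a hypersurface to have bad singularities. Section 3 constructs the $F$-rational threefold. Section 4 computes discrepancies and proves Theorem \ref{thm:mainMMP}.

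\section{Discrepancies and trace maps}

From now on $k$ is algebraically closed of characteristic $p>0$, and $A=k[t,t^{-1}]$. For a normal variety $X$ we regard $\omega_X$ as the sheaf of rational top forms that are regular in codimension one. We follow \cite{Kol} for the singularities of the minimal model program, and write $A_X(E)$ for the log discrepancy of a divisor $E$ over $X$. \emph{Rational} means pseudo-rational: $X$ is normal and Cohen--Macaulay, and $\pi_*\omega_Y=\omega_X$ for every proper birational $\pi\colon Y\to X$ with $Y$ normal.

\begin{remark}\label{rem:trace}
The trace of Frobenius $\Phi\colon F_*\omega_X\to\omega_X$ is the restriction of the Cartier operator on rational top forms. Let $q=p^e$. Then $\Phi^e(f^q\theta)=f\,\Phi^e(\theta)$ for every rational function $f$. If $x_1,\dots,x_n$ is a separating transcendence basis and $\Omega=\bigwedge_i dx_i/x_i$, then for $\nu\in\bZ^n$
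\[
\Phi^e(x^\nu\Omega)=\begin{cases}x^{\nu/q}\,\Omega&\text{if }\nu\in q\bZ^n,\\ 0&\text{otherwise.}\end{cases}
\]
Using local coordinates at the generic point of a divisor $E$ over $X$, we obtain
\begin{equation}\label{eq:order}
p\,(\ord_E\Phi(\theta)+1)\geq\ord_E\theta+1.
\end{equation}
\end{remark}

\begin{definition}[{\it cf.} \cite{Smi}, \cite{BST}]\label{def:Frational}
Let $R$ be a normal domain of finite type over $k$. Among the nonzero submodules $M\subseteq\omega_R$ with $\Phi(M)\subseteq M$ there is a smallest one, the \emph{parameter test submodule} $\tau(\omega_R)$. The ring is \emph{$F$-rational} when it is Cohen--Macaulay and $\tau(\omega_R)=\omega_R$.
\end{definition}

The formation of $\tau(\omega_R)$ commutes with localization. Direct summands of regular rings are $F$-regular, hence $F$-rational \cite{HH}, and $F$-rational varieties have rational singularities \cite{Smi}. By local duality, $\Phi$ is surjective on $\omega_{X,o}$ if $X$ is $F$-injective at $o$.

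\begin{remark}\label{rem:general}
Each of our examples $X$ is a normal affine variety over $\Spec A$ containing a closed curve $\Sigma$ that maps isomorphically to $\Spec A$. Fix any embedding of $X$. A general hyperplane section $H$ is normal \cite{Sei}, and by the classical Bertini theorem it meets $\Sigma$ transversally in a nonempty finite set. Let $o\in H\cap\Sigma$ and $c=t(o)\in k^\times$. After multiplication by a unit, a local equation of $H$ at $o$ has the form
\begin{equation}\label{eq:h}
h=t-c-\psi,\qquad \psi\in I_\Sigma\,\mathcal O_{X,o}.
\end{equation}
We use nothing else about $H$. This is why our results hold in every embedding.
\end{remark}

\begin{lemma}[{\it cf.} Corollary 2.43 in \cite{Kol}]\label{lem:tame}
Let $X\to Y$ be the quotient of a normal variety by a finite group of order prime to $p$ that acts freely in codimension one. Then $X$ is klt (resp.\ log canonical) if and only if $Y$ is.
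\end{lemma}

The next two lemmas will detect the bad singularities of all our hyperplane sections.

\begin{lemma}\label{lem:pole}
Let $o$ be a closed point of a normal variety $H$. Suppose that $\ord_E\theta\leq-2$ for some $\theta\in\omega_{H,o}$ and some divisor $E$ over $H$ with center $o$. Then at $o$ the variety $H$ is not rational, not log canonical and not $F$-injective.
\end{lemma}
\begin{proof}
The form $\theta$ is not regular on a normal model containing $E$, so $H$ is not rational. If $rK_H$ is Cartier at $o$, then $\theta^{\otimes r}$ is a regular multiple of a local generator of $\mathcal O_H(rK_H)$. Hence $A_H(E)\leq\ord_E\theta+1<0$, and $H$ is not log canonical. Finally, let $\lambda$ be the minimum of $\ord_E\eta+1$ over $\eta\in\omega_{H,o}$. It is finite, since $\omega_{H,o}$ is finitely generated, and it is negative. If $\Phi$ were surjective, \eqref{eq:order} would give $p\lambda\geq\lambda$, which is impossible.
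\end{proof}

The second lemma is the usual weighted blow-up computation ({\it cf.} \cite{Rei}). We include the proof because we cannot assume that the initial form is reduced.

\begin{lemma}\label{lem:weights}
Let $x_1,\dots,x_n$ be a regular system of parameters at a closed point $o$ of a smooth variety $W$, and let $H=V(f)$ be a reduced hypersurface through $o$. Give the $x_i$ positive rational weights, and let $\wt(f)$ be the least weight of a monomial in the power series expansion of $f$. Suppose that at least two monomials of $f$ have this weight and that
\[
\textstyle\sum_i\wt(x_i)<\wt(f).
\]
Then a local generator of $\omega_H$ has a pole of order at least two along some divisor over $H$ with center $o$.
\end{lemma}
\begin{proof}
Rescale the weights so that they form a primitive vector $w\in\bZ^n$. Shrink $W$ so that $f$ is regular and $x\colon W\to\bA^n$ is \'etale, with $o$ the only point over the origin. Completing $w$ to a basis of $\bZ^n$ gives a morphism
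\[
U=\Spec k[\xi,\eta_2^{\pm1},\dots,\eta_n^{\pm1}]\to\bA^n,\qquad x_i=\xi^{w_i}M_i(\eta),
\]
where the $M_i$ are Laurent monomials, which maps $\{\xi\neq0\}$ isomorphically onto the torus. Let $W'=W\times_{\bA^n}U$. The divisor $\{\xi=0\}$ of $W'$ is a torus with coordinates $\eta_i$, and it maps to $o$.

On $W'$ we have $f=\xi^{\wt(f)}f'$, where $f'|_{\xi=0}$ is a Laurent polynomial with at least two terms. So $H'=V(f')$ meets $\{\xi=0\}$ and does not contain it. Thus $H'\cap\{\xi\neq0\}$ is dense in $H'$ and is an open subset of $H$. In particular the hypersurface $H'$ is reduced. Up to a unit,
\[
\frac{dx_1\wedge\dots\wedge dx_n}{f}=\xi^{-\kappa}\,\frac{d\xi\wedge d\eta_2\wedge\dots\wedge d\eta_n}{f'},\qquad \kappa=\wt(f)-\sum_i w_i+1\geq2 .
\]
Taking residues gives $\theta=\xi^{-\kappa}\theta'$, where $\theta$ generates $\omega_H$ and $\theta'$ generates $\omega_{H'}$. Let $\nu\colon H''\to H'$ be the normalization, and let $E$ be a component of $\{\xi=0\}$ on $H''$. Since $\nu_*\omega_{H''}\subseteq\omega_{H'}=\mathcal O_{H'}\theta'$, we have $\ord_E\theta'\leq0$. Therefore $\ord_E\theta\leq-\kappa\leq-2$.
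\end{proof}

\section{$F$-rationality under general hyperplane sections}

Our threefold is a tame quotient of a cyclic cover branched along a generic combination of two $p$-th powers.

\begin{definition}\label{def:R}
Fix a power $q=p^e\geq3$, put $a=q^2+1$, and let
\[
S=A[u,v,s]/(s^a-u^{aq}-tv^{aq}).
\]
The equation is linear in $t$ and irreducible, so $S$ is a domain. In its fraction field set
\[
x=su^{-1}v^{a-1},\qquad y=u^av^{-a},\qquad g=s^av^{-aq}=y^q+t.
\]
The exponent vectors of these three Laurent monomials in $u,v,s$ span a lattice $\Lambda\subseteq\bZ^3$ of index $a^2(a+q-2)$, which is prime to $p$. The monomials $s^a$, $u^{aq}$, $v^{aq}$ have the same class in $\bZ^3/\Lambda$. So the group $\Gamma=\Hom(\bZ^3/\Lambda,k^\times)$ acts on the $A$-algebra $S$, and we define $R=S^\Gamma$.
\end{definition}

\begin{theorem}\label{thm:Frational}
Let $X=\Spec R$, with $R$ as in Definition \ref{def:R}.
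\begin{enumerate}
\item $X$ is an $F$-rational threefold.
\item In every embedding of $X$, a general hyperplane section has a point at which it is not rational, not log canonical and not $F$-injective.
\end{enumerate}
\end{theorem}

We first write down $R$ and its canonical module. Put
\[
\Omega=\frac{dx}{x}\wedge\frac{dy}{y}\wedge\frac{dt}{t},\qquad \theta_{d,i}=x^dy^ig^{-\lceil d/a\rceil}\,\Omega\qquad(d,i\in\bZ).
\]
Both $R$ and $\omega_R$ will be graded by the exponent $d$ of $x$.

\begin{lemma}\label{lem:bases}
The ring $R$ is a normal Cohen--Macaulay domain of dimension three, with fraction field $k(t,x,y)$. Moreover:
\begin{enumerate}
\item $R$ has an $A$-basis consisting of the elements $x^dy^ig^{-\lfloor d/a\rfloor}$ with
\[d/a\leq i\leq q\lfloor d/a\rfloor+d-d/a.\]
We have $R_d=0$ for $d<0$, $R_0=A$ and $R_1=0$.
\item $\omega_R$ has an $A$-basis consisting of the forms $\theta_{d,i}$ with
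\[d/a<i<q\lceil d/a\rceil+d-d/a.\]
We have $(\omega_R)_d=0$ for $d\leq0$.
\item $X$ is $F$-rational outside the curve $\Sigma=V(R_+)$, where $R_+=\bigoplus_{d>0}R_d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Differentiating the equation of $S$ with respect to $s$ and $t$ shows that $S$ is regular outside $V(u,v,s)$. Hence $S$ is normal and Cohen--Macaulay. So is $R$, because $|\Gamma|$ is invertible. We also have
\begin{equation}\label{eq:open}
S[1/uvs]^\Gamma=A[x^{\pm1},y^{\pm1},g^{-1}],
\end{equation}
which is the coordinate ring of an open subset of $X$ and gives the fraction field.

The ring $S$ has the $A$-basis $u^\alpha v^\beta s^\gamma$ with $\alpha,\beta\geq0$ and $0\leq\gamma<a$. The invariant Laurent monomials are
\begin{equation}\label{eq:monomial}
x^dy^ig^{-m}=u^{ai-d}\;v^{a(qm-i)+(a-1)d}\;s^{d-am}.
\end{equation}
This gives the basis in (1). The exponents of $u$ and $v$ in \eqref{eq:monomial} add up to $aqm+(a-2)d$, which is negative if $d<0$ and $m=\lfloor d/a\rfloor$. For $d=0$ the inequalities in (1) force $i=0$, and for $d=1$ they have no integer solution.

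In $k$ we have $a=1$, and $ds$ is a multiple of $dt$. It follows that $\Omega=\frac{du}{u}\wedge\frac{dv}{v}\wedge\frac{dt}{t}$. The module $\omega_S$ is generated by $s^{1-a}\,du\wedge dv\wedge dt$, so it has the $A$-basis $u^\alpha v^\beta s^\gamma\,\Omega$ with $\alpha,\beta>0$ and $-a<\gamma\leq0$. The extension $R\subseteq S$ is tamely ramified in codimension one. Hence, on passing from a prime divisor of $X$ to one above it, $\ord\theta+1$ is multiplied by the ramification index, for every rational top form $\theta$. Therefore $\omega_R=(\omega_S)^\Gamma$, and \eqref{eq:monomial} gives the basis in (2). If $d\leq0$ and $m=\lceil d/a\rceil$, then $aqm+(a-2)d\leq0$, so no basis element has degree $d$.

Finally, if $f\in R_+$ is nonzero, then $f\in(u,v,s)S$. So $R_f$ is a direct summand of the regular ring $S_f$, which proves (3).
\end{proof}

The next lemma is the main step. It adapts the extraction of coefficients in the proof of \cite[Theorem 3.3]{MPRTZ}, with $t$ as the generic coefficient.

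\begin{lemma}\label{lem:surjective}
For every $d\geq1$ we have $\Phi^e\big((\omega_R)_{qd}\big)\supseteq(\omega_R)_d$.
\end{lemma}
\begin{proof}
The left side is an $A$-module, so it is enough to show that it contains each basis element $\theta_{d,i}$. Put
\[
\ell=\lfloor d/a\rfloor,\qquad m=\lceil d/a\rceil,\qquad m'=\lceil qd/a\rceil,\qquad N=qm-m'.
\]
Since $q(m-1)<qd/a\leq qm$, we have $0\leq N\leq q-1$. Let $J$ be the set of integers $j$ with
\[
\ell+1\leq j\leq m'+d-\ell-1 .
\]
By Lemma \ref{lem:bases}(2), the form $\theta_{qd,qj}$ lies in $\omega_R$ for every $j\in J$. The indices $i$ of the basis elements $\theta_{d,i}$ form the interval obtained by extending $J$ to the right by $N$. Since $m'\geq 3d/a>2\ell$, the set $J$ has at least $d$ elements.

For $j\in J$ we have
\[
\theta_{qd,qj}=(x^dy^jg^{-m})^q\,g^N\Omega,\qquad g^N=\sum_{\beta=0}^N\binom{N}{\beta}y^{q\beta}t^{N-\beta}.
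\]
The exponents of $t$ in this sum are distinct modulo $q$. By Remark \ref{rem:trace}, the trace therefore isolates any one term:
\begin{equation}\label{eq:extract}
\Phi^e\big(t^{\beta-N}\theta_{qd,qj}\big)=\binom{N}{\beta}\,\theta_{d,j+\beta}\qquad(0\leq\beta\leq N).
\end{equation}
It remains to write each index $i$ as $j+\beta$ with $j\in J$ and $\binom N\beta\neq0$ in $k$.

If $d\leq q$, then $qd<a$, so $m=m'=1$ and $N=q-1$. In this case $\binom{N}{\beta}=(-1)^\beta$ in $k$, and every $\beta$ is available. If $d>q$, then $J$ has more than $N$ elements, so $J$ and $J+N$ together cover all the indices. In this case $\beta=0$ and $\beta=N$ suffice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Frational}]
(1) We argue as in the graded criterion of Fedder and Watanabe \cite{FW}. By Lemma \ref{lem:bases}(3), a power of $R_+$ annihilates $\omega_R/\tau(\omega_R)$. So $\tau(\omega_R)$ contains $(\omega_R)_d$ for all large $d$. For any $d\geq1$ and $r\gg0$, Lemma \ref{lem:surjective} now gives
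\[
(\omega_R)_d\subseteq\Phi^{er}\big((\omega_R)_{q^rd}\big)\subseteq\Phi^{er}(\tau(\omega_R))\subseteq\tau(\omega_R).
\]
As $\omega_R$ vanishes in degrees $d\leq0$, we get $\tau(\omega_R)=\omega_R$. Since $R$ is Cohen--Macaulay, it is $F$-rational.

(2) Put $z=x^a/g$ and consider the hypersurface
\[
V=\Spec A[y^{\pm1},x,z]\big/\big(x^a-z(y^q+t)\big).
\]
The basis elements of $R$ can be written as $y^iz^{\lfloor d/a\rfloor}x^{d-a\lfloor d/a\rfloor}$. So there is a birational morphism $V\to X$, and by \eqref{eq:open} it is an open immersion on $\{x\neq0\}$. Because $R_1=0$, we have
\begin{equation}\label{eq:gap}
R_+\,\mathcal O_V\subseteq(x^2,z).
\end{equation}
The form $\theta=\theta_{1,1}=dx\wedge dy\wedge dt/(tg)$ belongs to $\omega_R$ by Lemma \ref{lem:bases}(2). By the residue formula for a hypersurface, it generates $\omega_V$.

Let $H$, $o$, $c$ and $h$ be as in Remark \ref{rem:general}. Let $o'\in V$ be the point with $x=z=0$, $t=c$ and $y=(-c)^{1/q}$. It maps to $o$. Put $y'=y-(-c)^{1/q}$. By \eqref{eq:h} and \eqref{eq:gap}, near $o'$ the pull-back of $h$ extends to a function $t-c-\psi$ on the ambient space of $V$, with $\psi\in(x^2,z)$. Its zero locus $W$ is smooth at $o'$, with regular parameters $x,y',z$. Near $o'$, the preimage $H'$ of $H$ is the hypersurface in $W$ defined by
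\[
f=x^a-z\,y'^{\,q}-z\psi.
\]
The monomials $x^a$ and $zy'^{\,q}$ occur in $f$, since neither belongs to $z(x^2,z)$. In particular $x$ does not divide $f$. So, near $o'$, a dense open subset of $H'$ is an open subset of $H$, and $H'$ is reduced.

Assign the weights
\[
\wt(x)=\frac12,\qquad\wt(y')=\frac1q,\qquad\wt(z)=\frac a2-1.
\]
Then $\wt(\psi)\geq1$, so $\wt(f)=a/2$, and this value is attained by both $x^a$ and $zy'^{\,q}$. The three weights add up to $\frac a2-\frac12+\frac1q$, which is less than $\frac a2$ because $q\geq3$. By Lemma \ref{lem:weights}, a generator of $\omega_{H'}$ has a pole of order at least two along a divisor $E$ centered at $o'$. We may regard $E$ as a divisor over $H$ centered at $o$.

The residue of $\theta/h$ generates $\omega_{H'}$ at $o'$, because $\theta$ generates $\omega_V$. The same rational form lies in $\omega_{H,o}$, because $\theta\in\omega_R$. Lemma \ref{lem:pole} finishes the proof.
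\end{proof}

\begin{corollary}
In every positive characteristic, Bertini's theorem fails for $F$-rational threefolds and for threefolds with rational singularities.
\end{corollary}
\begin{proof}
This follows from Theorem \ref{thm:Frational}, since $F$-rational singularities are rational.
\end{proof}

The dimension cannot be lowered, because a general hyperplane section of a normal surface is smooth.

\section{Behavior of discrepancies under general hyperplane sections}

We now turn to Theorem \ref{thm:mainMMP}. Here the terms of the generic combination are separated by the derivation $\partial/\partial t$, in place of the trace.

\begin{definition}\label{def:X}
Let $m\geq1$, and let $a_1,\dots,a_m\geq2$ be integers prime to $p$. Let $q>1$ be a power of $p$, and let $b$ be a positive multiple of $q$. Define $X\subseteq\Spec A[x_1,\dots,x_m,y,z]$ to be the zero locus of
\[
g=x_1^{a_1}+\dots+x_m^{a_m}+y^q+tz^b.
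\]
Write $(e_1,\dots,e_{m+2})=(a_1,\dots,a_m,q,b)$, and set
\[
\rho=\sum_i\frac1{e_i},\qquad\varphi(d)=\sum_i\left\lceil\frac d{e_i}\right\rceil-d.
\]
\end{definition}

The hypersurface $X$ is irreducible of dimension $m+2$. Differentiating with respect to $t$ and the $x_i$ shows that its singular locus is the curve $\Sigma=V(x_1,\dots,x_m,y,z)$. In particular $X$ is normal.

\begin{theorem}\label{thm:criterion}
Let $X$ be as in Definition \ref{def:X}.
\begin{enumerate}
\item Let $\mu\geq1$. If $\varphi(d)\geq\mu$ for all integers $d\geq1$, then $A_X(E)\geq\mu$ for every divisor $E$ centered in $\Sigma$. In particular, $X$ is canonical if $\rho>1$.
\item Let $a=\max_ia_i$. If $a>b$ and $\rho<1+\frac1{ab}$, then in every embedding a general hyperplane section of $X$ is not log canonical and does not have rational singularities.
\item If $q=b=p$ and $1<\rho<1+\frac1p$, then $X$ has a klt quotient $Y$ by a finite cyclic group such that, in every embedding, a general hyperplane section of $Y$ is not log canonical.
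\end{enumerate}
\end{theorem}
\begin{proof}
(1) The monomial ideal $\mathfrak a=(x_1^{a_1},\dots,x_m^{a_m},y^q,z^b)$ vanishes only at the origin of $\bA^{m+2}$. Choose a proper birational toric morphism $T\to\bA^{m+2}$, an isomorphism away from the origin, such that $T$ is smooth and $\mathfrak a\mathcal O_T$ is invertible. The exceptional divisors $E_w$ correspond to vectors $w\in\bZ_{>0}^{m+2}$.

On a toric chart, let $M$ be the one among the given generators of $\mathfrak a$ that generates $\mathfrak a\mathcal O_T$. We can write
\[
g=Mg',\qquad g'=M_1+\dots+M_m+M_y+tM_z,
\]
where $M_i=x_i^{a_i}/M$, $M_y=y^q/M$ and $M_z=z^b/M$ are regular and one of them equals $1$. The functions $g'$ define a hypersurface $X'\subseteq T\times\Spec A$.

We claim that $X'$ is smooth and transverse to $O\times\Spec A$ for every torus orbit $O$. Let $P\in X'$. Since $g'(P)=0$, at least two terms of $g'$ are nonzero at $P$. If $M_z(P)\neq0$, then $\partial g'/\partial t$ is nonzero at $P$. Otherwise $M_i(P)\neq0$ for some $i$. The torus-invariant vector field $\delta=x_i\,\partial/\partial x_i$ is regular on $T$ and tangent to all orbits, and $\delta M=\lambda M$ for some $\lambda\in k$. From $\delta g=a_iMM_i$ we get $\delta g'=a_iM_i-\lambda g'$, which is nonzero at $P$. This proves the claim.

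Thus $\pi\colon X'\to X$ is a resolution, and adjunction gives
\[
K_{X'}-\pi^*K_X=\sum_w\Big(\sum_iw_i-d_w-1\Big)\,(E_w\times\Spec A)|_{X'},\qquad d_w=\min_ie_iw_i.
\]
Since $w_i\geq\lceil d_w/e_i\rceil$, each coefficient is at least $\varphi(d_w)-1\geq\mu-1\geq0$. If $E$ is centered in $\Sigma$, then its center on $X'$ lies in one of these divisors. Hence $A_X(E)\geq A_{X'}(E)+\mu-1\geq\mu$. If $\rho>1$, then $\varphi(d)\geq(\rho-1)d>0$, so we may take $\mu=1$.

(2) Let $H$, $o$, $c$ and $h$ be as in Remark \ref{rem:general}. Extend $h$ to a function $t-c-\psi$ on the ambient space near $o$, with $\psi\in(x_1,\dots,x_m,y,z)$, and let $W$ be its zero locus. Put $y'=y+c^{1/q}z^{b/q}$. Then $W$ is smooth at $o$, with regular parameters $x_1,\dots,x_m,y',z$, and $H$ is defined in $W$ by
\begin{equation}\label{eq:section}
f=x_1^{a_1}+\dots+x_m^{a_m}+y'^{\,q}+\psi z^b.
\end{equation}
Assign the weights
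\[
\wt(x_i)=\frac1{a_i},\qquad\wt(y')=\frac1q,\qquad\wt(z)=\frac1b-\frac1{ab}.
\]
All of them are at least $1/a$, because $a>b\geq q$. So $\wt(\psi)\geq1/a$ and $\wt(\psi z^b)\geq1$. Hence $\wt(f)=1$, and this value is attained by $x_1^{a_1}$ and $y'^{\,q}$. The weights add up to $\rho-\frac1{ab}<1$. Now apply Lemmas \ref{lem:weights} and \ref{lem:pole}.

(3) Let $D=pa_1\cdots a_m$. Choose a rational number $\zeta$ with $0<\zeta\leq1/D$ and $\rho-\frac1p+\zeta<1$. Then choose an integer $r\geq D/\zeta$ prime to $D$. Let the group of $r$-th roots of unity act with weight $D/a_i$ on $x_i$, weight $D/p$ on $y$ and $z$, and trivially on $t$. The action preserves $X$, and it is free outside $\Sigma$ because these weights are prime to $r$. By (1) and Lemma \ref{lem:tame}, the quotient $Y$ is klt.

The curve $\Sigma$ maps isomorphically to a curve in $Y$ whose ideal is generated by the nonconstant invariant monomials in $x_1,\dots,x_m,y,z$. Each of these has ordinary degree at least $r/D\geq1/\zeta$. Let $H$ be a general hyperplane section of $Y$, and let $\widetilde H\subseteq X$ be its preimage. Then $\widetilde H$ is Cohen--Macaulay of dimension at least two and is \'etale over $H$ outside a finite set, so it is normal.

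Apply Remark \ref{rem:general} to $Y$. As in (2), at a point of $\Sigma$ the divisor $\widetilde H$ is given by \eqref{eq:section}, where now $\psi$ vanishes to order at least $1/\zeta$. Take $\wt(x_i)=1/a_i$, $\wt(y')=1/p$ and $\wt(z)=\zeta$. All weights are at least $\zeta$, so $\wt(\psi)\geq1$. Again $\wt(f)=1$ is attained by $x_1^{a_1}$ and $y'^{\,p}$, and the weights add up to $\rho-\frac1p+\zeta<1$. By Lemmas \ref{lem:weights} and \ref{lem:pole}, $\widetilde H$ is not log canonical. By Lemma \ref{lem:tame}, neither is $H$.
\end{proof}

It remains to choose the exponents. We use variants of Sylvester's classical construction of sums of unit fractions close to $1$.

\begin{corollary}\label{cor:terminal}
For every $p$ and every $\mu\geq2$ there is a terminal affine hypersurface $X$ over $k$, with $A_X(E)\geq\mu$ for all $E$ centered in its singular locus, whose general hyperplane section in every embedding is not log canonical.
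\end{corollary}
\begin{proof}
Increasing $\mu$, we may assume that it is an integer prime to $p$. Choose a power $q\geq\mu+2$ of $p$, and let $b=q$. Set
\[
L=\mu^2q,\qquad L'=L(L+\mu),\qquad a=L'-\mu,\qquad m_1=\mu^2(q-2),\qquad m_2=\mu m_1.
\]
Take for the $a_i$ the number $L+\mu$ repeated $m_1$ times and the number $a$ repeated $m_2$ times. These are prime to $p$, and $a>L+\mu>q$. We have
\[
\epsilon:=1-\frac2q-\frac{m_1}{L+\mu}=\frac{m_1}{L}-\frac{m_1}{L+\mu}=\frac{m_2}{L'}<\frac{\mu}{L}=\frac1{\mu q}.
\]
Therefore $\rho-1=\frac{m_2}a-\epsilon=\frac{\epsilon\mu}a<\frac1{aq}$, and Theorem \ref{thm:criterion}(2) applies.

To bound $\varphi$, define two functions on $\bZ$ by
\[
\chi_0(d)=d-2\left\lfloor\frac dq\right\rfloor,\qquad\chi_1(d)=\chi_0(d)-m_1\left\lfloor\frac d{L+\mu}\right\rfloor.
\]
They satisfy $\chi_0(d+L)=\chi_0(d)+m_1$ and $\chi_1(d+L')=\chi_1(d)+m_2$.

Suppose $d\geq\mu$. Then $\chi_0(d)\geq\mu$, since $\chi_0(d)=d$ for $d<q$ and $\chi_0(d)\geq q-2$ for $d\geq q$. Let $j=\lfloor d/(L+\mu)\rfloor$. Then $d-jL\geq\mu$, whether or not $j=0$. Hence
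\[
\chi_1(d)=\chi_0(d-jL)\geq\mu\qquad\text{for all }d\geq\mu.
\]
Now let $d\geq1$ be arbitrary, and put $j=\lceil d/a\rceil$. Then $jL'-d\geq j\mu\geq\mu$, so
\[
\varphi(d)=jm_2+\chi_1(-d)=\chi_1(jL'-d)\geq\mu.
\]
Theorem \ref{thm:criterion}(1) gives the bound on log discrepancies. As $X$ is smooth outside $\Sigma$ and $\mu\geq2$, it is terminal.
\end{proof}

\begin{corollary}\label{cor:canonical}
There is a canonical affine hypersurface over $k$ whose general hyperplane section in every embedding is not log canonical. It can be taken of dimension four if $p\leq5$, and of dimension at most $n$ if $2p\leq\sigma_{n-3}$.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:criterion}, we need exponents with $a=\max_i a_i>b$ and $0<\rho-1<1/(ab)$. For $p\leq5$ we use the following fourfolds.
\[
\begin{array}{c|l|c|c}
p&\qquad\quad g&\rho-1&1/(ab)\\ \hline
2&x_1^3+x_2^5+y^4+tz^4&1/30&1/20\\
3&x_1^2+x_2^{17}+y^3+tz^9&1/306&1/153\\
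5&x_1^2+x_2^9+y^5+tz^5&1/90&1/45
\end{array}
\]

Let $p\geq7$ and take $q=b=p$. We choose $a_1,a_2,\dots$ in turn, writing
\[
\frac1{\gamma_j}=1-\frac2p-\sum_{i\leq j}\frac1{a_i}.
\]
Thus $\gamma_0>1=\sigma_0$. As long as $\gamma_j\leq2p$, let $a_{j+1}$ be the least integer that exceeds $\gamma_j$ and is prime to $p$. Then $a_{j+1}\leq\gamma_j+2$, and
\[
\gamma_{j+1}=\frac{\gamma_j\,a_{j+1}}{a_{j+1}-\gamma_j}>\gamma_j.
\]
If $a_{j+1}\leq\gamma_j+1$, then $\gamma_{j+1}\geq\gamma_j(\gamma_j+1)$. Otherwise $p$ divides $\lfloor\gamma_j\rfloor+1$, so $\gamma_j\geq p-1$ and $\gamma_{j+1}\geq\gamma_j(\gamma_j+2)/2>2p$. Hence $\gamma_j>\sigma_j$ as long as the process continues. It therefore stops at some $j\leq n-3$, with $\gamma:=\gamma_j>2p$.

Choose the last exponent $a=a_{j+1}$ prime to $p$ with $\gamma-2\leq a<\gamma$. Then $a>p$ and
\[
0<\rho-1=\frac{\gamma-a}{a\gamma}<\frac1{ap}.
\]
We check that $a\geq a_i$ for $i\leq j$. This is clear if $a_i\leq p$. If $a_i>p$, then $\gamma_{i-1}\geq a_i-2\geq4$, so $\gamma\geq\gamma_i\geq\gamma_{i-1}a_i/2\geq2a_i$ and $a\geq2a_i-2\geq a_i$. The resulting hypersurface has dimension $j+3\leq n$.
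\end{proof}

\begin{corollary}\label{cor:klt}
If $n\geq3$ and $p<2\sigma_{n-2}$, there is a klt affine variety of dimension $n$ over $k$ whose general hyperplane section in every embedding is not log canonical.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:criterion}(3), we need $n-2$ integers $a_i\geq2$ prime to $p$ with
\begin{equation}\label{eq:window}
\frac1p<1-\sum_i\frac1{a_i}<\frac2p.
\end{equation}
The inequalities are strict, so it suffices to find at most $n-2$ such integers and take the others very large. For $p=2$ take $a_1=3$.

Let $p$ be odd, and let $j$ be the least integer with $p<2\sigma_j$. Then $1\leq j\leq n-2$, and $\sigma=\sigma_{j-1}$ satisfies $2\sigma<p$. Put $a_i=\sigma_{i-1}+1$ for $i<j$, so that $1-\sum_{i<j}1/a_i=1/\sigma$. For integers $a>\sigma$ let
\[
\gamma(a)=\Big(\frac1\sigma-\frac1a\Big)^{-1}=\frac{\sigma a}{a-\sigma}.
\]
We have $\gamma(\sigma+1)=\sigma_j>p/2$, $\gamma(2\sigma)=2\sigma<p$, and $\gamma(a+1)>\gamma(a)/2$. So the least $a>\sigma$ with $\gamma(a)<p$ satisfies $a\leq2\sigma$ and $\gamma(a)>p/2$. Take $a_j=a$. All of $a_1,\dots,a_j$ are less than $p$, and \eqref{eq:window} holds.
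\end{proof}

Together with Theorem \ref{thm:known}, this completes the picture in dimension three.

\begin{corollary}
Bertini's theorem holds for klt (resp.\ log canonical) quasi-projective threefolds over $k$ if and only if $p\geq5$.
\end{corollary}
\begin{proof}
For $p\geq5$ this is Theorem \ref{thm:known}(2). For $p=2$ and $p=3$, apply Corollary \ref{cor:klt} with $n=3$. The examples are cyclic quotients of $x^3+y^2+tz^2=0$ and of $x^2+y^3+tz^3=0$, respectively.
\end{proof}

\begin{remark}
Since $\sigma_j\geq2^{2^{j-1}}$ for $j\geq1$, Corollaries \ref{cor:canonical} and \ref{cor:klt} give examples of dimension at most $\log_2\log_2p+O(1)$. We do not know whether Bertini's theorem holds for klt varieties of a fixed dimension $n\geq4$ once $p$ is large enough. If it does, Corollary \ref{cor:klt} shows that the required bound on $p$ grows at least doubly exponentially with $n$.
\end{remark}

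\end{document}
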